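# A Monte Carlo method without dynamical sign problem for spin-boson networks: Polynomial cost and a complexity transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the real-time dynamics of $N$ interacting spins on a network of bounded degree, each coupled to its own harmonic bath. For Ohmic and sub-Ohmic baths at any positive temperature and any nonzero coupling, we construct a Monte Carlo method whose variance is bounded uniformly in $N$ and $t$, and whose cost for accuracy $\varepsilon$ is polynomial in $N$, $t$ and $1/\varepsilon$. It applies when the off-diagonal terms of the Hamiltonian lie below a threshold independent of $N$ and $t$. The threshold tends to infinity with the temperature. The diagonal interactions may be arbitrarily strong, and no Markovian approximation or relaxation assumption is used. Conversely, the dynamics is BQP-hard above a second threshold, and for weakly coupled Ohmic baths the two thresholds agree up to a constant factor. For spectral exponent $s>2$, it is BQP-hard however weak the Hamiltonian is. The main tool is a partial resummation of linked diagrams, solved by least squares.

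**Keywords:** Open quantum system, dynamical sign problem, partial resummation, error growth, classical simulation

## 1. Introduction

A spin coupled to a bath of harmonic oscillators is the basic model of a non-Markovian open quantum system [3]. Monte Carlo evaluation of its real-time path integral suffers from the dynamical sign problem: the variance grows rapidly with the simulation time. The inchworm method [2] reduces this growth by partial resummation. Cai, Lu and Yang [1] analyzed the method and found that it exchanges the sign problem for amplification of earlier errors. At truncation order $\bar M$, their error bound grows like $\exp(Ct^{(\bar M+1)/2})$. This leaves the question behind their analysis: when can both kinds of exponential growth be removed?

For a system of fixed size, much is now known. General impurity dynamics is BQP-complete [4, 5], smooth bosonic baths admit quasipolynomial algorithms [6], and a single spin in a zero-temperature Ohmic bath has an influence functional of polynomial bond dimension [7]. These results give no polynomial bound in the number of interacting spins. Inchworm and tensor network methods have been developed for spin chains with a bath at every site [8, 9, 10], but we know of no such bound for them either. Thresholds for efficient simulation of many-body systems are known for Markovian noise [11, 12, 13, 14]. The non-Markovian case is listed as a future direction in both [11] and [12].

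We prove that the many-spin model has a regime, uniform in the system size and the time, in which neither kind of exponential growth occurs. We also prove that the regime must end unless $\mathrm{BPP}=\mathrm{BQP}$. For an Ohmic bath with fixed temperature and cutoff and with coupling $\xi\le1$, the results read
$$
\Delta\le c_1\xi:\ \text{polynomial cost},\qquad\qquad \Delta\ge c_2\xi:\ \text{BQP-hard},
$$
where $\Delta$ bounds the off-diagonal terms.

Several ingredients are known. The outer loop is the gate-by-gate sampler of Bravyi, Gosset and Liu [15], applied in the coherent-state representation of Diósi, Gisin and Strunz [16]; see [17] for related jump processes. Thermal noise is treated in part as a classical field, as in [18]. The diagrams satisfy the Kirkwood–Salsburg equations of a polymer model [19]. The idea of determining a ratio of partition functions from linear constraints on a tree of coupled configurations is due to Moitra [20], for positive weights. Here the weights are complex, the partition functions may vanish, and the memory decays only algebraically. We handle this with an exact bilinear identity and with estimates that use unitarity in place of positivity.

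Section 2 presents the sampler in an abstract setting. Section 3 introduces the model and the method, and Section 4 states the main results. The error estimates are proved in Section 5 and the statements on thermal baths in Section 6. Section 7 concludes.

## 2. A stochastic numerical method for unitary evolutions

Let $\mu$ be a probability measure on a space of variables $\zeta$. For functions of $x\in\{\pm1\}^N$ and $\zeta$, put
$$
\|\psi\|^2=\sum_x\int|\psi(x,\zeta)|^2\,d\mu(\zeta). \tag{1}
$$
A unit vector defines the *Born law* $|\psi|^2d\mu$. Let $\psi_0,\dots,\psi_n$ be unit vectors, and suppose that the Born law of $\psi_0$ can be sampled. Each step $\psi_m\to\psi_{m+1}$ is of one of two kinds:

- a *transport step*, where a known map of $(x,\zeta)$ carries one Born law to the next;
- a *gate step*, where $\psi_{m+1}=U\psi_m$ for a unitary $U$ on a set $X$ of spins.

The method follows a single point $(x,\zeta)$. At a transport step it applies the map. At a gate step it forms the vector
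$$
v(x')=\frac{\psi_m(x',\zeta)}{\psi_m(x,\zeta)},\qquad x'=x\text{ outside }X, \tag{2}
$$
and replaces $x$ by $x'$ with probability $|(Uv)(x')|^2/\|v\|_2^2$. To estimate an observable $O$, it forms (2) for $\psi_n$ on the support of $O$ and returns $\langle v,Ov\rangle/\|v\|_2^2$.

### 2.1. Main result for unitary evolutions

Replace $v$ by an approximation $\tilde v$ with $\tilde v(x)=1$, computed with fresh random numbers, and call the resulting estimator $\tilde O$. Let $\varepsilon_m=\mathbb E\|\tilde v-v\|_2$, where $(x,\zeta)$ has the *exact* Born law of $\psi_m$. Set $\varepsilon_m=0$ at transport steps.

**Proposition 1.** *The law of the final point is within total variation distance $2\sum_{m<n}\varepsilon_m$ of the Born law of $\psi_n$. Moreover,*
$$
|\tilde O|\le\|O\|,\qquad |\mathbb E\tilde O-\langle\psi_n,O\psi_n\rangle|\le4\|O\|\sum_{m\le n}\varepsilon_m .
$$

### 2.2. Discussion on the sign problem and the error amplification

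The estimator is bounded, so its variance does not grow. Errors are propagated by Markov kernels, so they add without amplification. The whole difficulty now lies in (2), a ratio of two oscillatory path integrals. Only its mean error under the Born law matters, and we shall compute it without evaluating either path integral.

## 3. Introduction to the Monte Carlo method for spin-boson networks

### 3.1. Spin-boson networks

In the interaction picture of the baths, the Hamiltonian is
$$
H(t)=\sum_{X\in\mathcal X}\big(E_X(t)+V_X(t)\big)+\sum_{i=1}^N\sigma^z_i\,W_i(t). \tag{3}
$$
Here $\mathcal X$ is a collection of sets of spins that includes all singletons. The Hermitian operators $E_X,V_X$ act on $X$ and are piecewise continuous in time, and $E_X$ is diagonal in the $\sigma^z$ basis.

The baths are independent, with continuous correlation function $B(t-u)=\langle W_i(t)W_i(u)\rangle$. The reduced dynamics depends on them only through $B$. We may therefore take each bath to be in a Fock vacuum, with
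$$
W(t)=\mathrm i\big(a^\dagger(g(t))-a(g(t))\big),\qquad\langle g(t),g(u)\rangle=B(t-u).
$$
This includes thermal baths, for which the standard family is
$$
B(t)=\frac\xi2\int_0^\infty\omega_c^{1-s}\omega^se^{-\omega/\omega_c}\Big[\coth\frac{\beta\omega}2\cos\omega t-\mathrm i\sin\omega t\Big]d\omega . \tag{4}
$$
The bath is Ohmic for $s=1$ and sub-Ohmic for $0<s<1$. The spins start in a basis state $x^0$, and $\rho_s(t)$ denotes their reduced density matrix.

### 3.2. Discrete path integral

Let $h$ be the time step. In step $j$ we first apply the bath gates $\exp(-\mathrm i\sigma_i^z\int W_i)$. We then apply the system gates
$$
U_{X,j}=\exp\Big(-\mathrm i\int V_X\Big)\exp\Big(-\mathrm i\int E_X\Big)
$$
in a fixed order, singletons first. All integrals are over step $j$.

Split $B=B_0+B_1$ into continuous positive-definite functions with $B_1$ real. Let $G_{jl}$ be the integral of $B_0(t-u)$ over steps $j$ and $l$, and factor it as $G_{jl}=\bar g_j\cdot g_l$, where the dot is bilinear. Give each spin a standard complex Gaussian vector $\zeta_i$, let $\mu$ be their joint law, and put $z_{ij}=g_j\cdot\zeta_i$. On holomorphic functions of $\zeta$, the bath gate for $B_0$ is
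$$
\psi\longmapsto e^{x_iz_{ij}-G_{jj}/2}\,\psi(x,\dots,\zeta_i-x_i\bar g_j,\dots).
$$
Completing the square shows that this is a transport step, with map $\zeta_i\mapsto\zeta_i+x_i\bar g_j$. Starting from $\psi_0=1[x=x^0]$, we obtain at any point of the circuit
$$
\psi(x,\zeta)=\sum_{\sigma:\,x^0\to x}e^{z\cdot\sigma-Q(\sigma)}\prod_{\text{system gates}}\langle\sigma_{\rm out}|U_{X,j}|\sigma_{\rm in}\rangle . \tag{5}
$$
Here $\sigma_{ij}$ is the value of spin $i$ at its $j$th bath gate, and
$$
Q(\sigma)=\sum_i\Big(\frac12\sum_jG_{jj}\sigma_{ij}^2+\sum_{l<j}G_{jl}\sigma_{ij}\sigma_{il}\Big).
$$
For real arrays write $\langle f,f'\rangle=\sum_if_i^{\mathsf T}(\operatorname{Re}G)f_i'$. Then $2\operatorname{Re}Q(\sigma)=\langle\sigma,\sigma\rangle$.

The influence functional of a pair of paths is $\exp(\sum_i\sigma_i'^{\mathsf T}G\sigma_i-Q(\sigma)-\overline{Q(\sigma')})$. Its exponent is additive in $G$, and for real $G$ it equals $-\frac12\langle\sigma-\sigma',\sigma-\sigma'\rangle$. Hence $B_1$ is reproduced exactly by a classical noise. We draw independent centered real Gaussian vectors $\chi_i$, whose covariances are the step integrals of $B_1$, and add $\chi_{ij}\sigma_i^z$ to $\int E_{\{i\}}$ in step $j$. Our estimates for the circuit are uniform in the diagonal terms, so we regard $\chi$ as fixed.

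### 3.3. Linked diagrams

Fix a point of the circuit and a length $L$ that is a multiple of $h$. Group the steps up to that point into *slabs* of length $L$, the last one having length in $[L,2L)$. A *cell* $c$ is a pair consisting of a spin and a slab, and $\Lambda$ is the set of cells. The path $\sigma_c$ lists all values of the spin in that slab, including its entering and leaving values.

The *reference path* is constant on each cell:
$$
\bar\sigma_c=\operatorname{sgn}\operatorname{Re}\sum_{(i,j)\in c}z_{ij},\qquad\operatorname{sgn}0=1. \tag{6}
$$
If the elapsed time is less than $L$, we use a single slab and set $\bar\sigma=x^0$ instead.

Let $d_c$ be the array equal to $\sigma-\bar\sigma$ on $c$ and zero elsewhere. Put
$$
u_c=\exp\big(z\cdot d_c-Q(\bar\sigma+d_c)+Q(\bar\sigma)\big),
$$
multiplied in the first and last slabs by the indicators of the boundary values $x^0$ and $x$. Cells are joined by three types of *factors* $e$. Each has a value $f_e$ and a decoupled value $\bar f_e=\prod_{c\in e}\bar f_{e,c}(\sigma_c)$.

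- A *plaquette* consists of the cells of a set $X\in\mathcal X$ in one slab. Its value is the product of the matrix elements of the gates $U_{X,j}$ applied in that slab. Its decoupled value is the indicator that no spin changes at these gates, times the phase that their diagonal parts give to $\bar\sigma$. We attach the phase to one of its cells.
- A *link* consists of two consecutive cells $c,c'$ of one spin. Its value is the indicator that their paths match at the common endpoint. Its decoupled value has $\bar f_{e,c}=1[\bar\sigma_c=\bar\sigma_{c'}]\,1[\sigma_c=\bar\sigma_c\text{ at that endpoint}]$, and likewise for $c'$.
- A *bond* consists of any two cells of one spin, with $c$ later than $c'$. It has $f_e=\exp(-d_c^{\mathsf T}Gd_{c'})$ and $\bar f_{e,c}=\bar f_{e,c'}=1$.

Since $Q$ is quadratic, (5) becomes
$$
\psi=e^{z\cdot\bar\sigma-Q(\bar\sigma)}\sum_{(\sigma_c)}\prod_cu_c\prod_ef_e .
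$$

A *linked diagram* $\mathfrak q$ is a nonempty set of $|\mathfrak q|$ cells together with a set of factors, contained in it, that connects it. It is *trivial* if it has one cell and no factor. Its weight is
$$
w_x(\mathfrak q)=\sum_{(\sigma_c)_{c\in\mathfrak q}}\ \prod_{e\in\mathfrak q}(f_e-\bar f_e)\prod_{c\in\mathfrak q}\Big(u_c\prod_{e\ni c,\ e\notin\mathfrak q}\bar f_{e,c}\Big). \tag{7}
$$
A *family* $F$ is a set of diagrams with disjoint cells. We write $S(F)$ for its set of cells and $w_x(F)$ for the product of its weights. Define the partial sums
$$
Y(S,x)=e^{z\cdot\bar\sigma-Q(\bar\sigma)}\sum_{F:\ S(F)=\Lambda\setminus S}w_x(F).
$$
Expanding $f_e=\bar f_e+(f_e-\bar f_e)$ and collecting connected components gives $Y(\emptyset,x)=\psi(x,\zeta)$. Separating the diagram that contains a given cell $c\notin S$ gives
$$
Y(S,x)=\sum_{\mathfrak q\ni c,\ \mathfrak q\cap S=\emptyset}w_x(\mathfrak q)\,Y(S\cup\mathfrak q,x). \tag{8}
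$$

### 3.4. Numerical method

We now approximate one entry $v(x')$ of (2), with $x'\ne x$. Let $R$ consist of the last cells of the spins on which $x$ and $x'$ differ. Then
$$
Y(S,x)=Y(S,x')\qquad\text{if }S\supseteq R. \tag{9}
$$
The method has a cutoff $\delta\in(0,1)$ and a sample size $N_s$. It also uses constants $A\ge1$, $\lambda\le A^{-3}$, $\theta\in(0,1)$ and $\varphi(e)\in(0,1]$, fixed in Section 4.1. Let $n(F)$ be the number of cells in the nontrivial diagrams of $F$, and set
$$
\varphi(F)=\prod_{e\in F}\varphi(e),\qquad a(F)=A^{|S(F)|}\lambda^{n(F)}\varphi(F).
$$

**The tree.** Its nodes are pairs $\nu=(F,F')$ of families, with cell sets $S,S'$. The root is $(\emptyset,\emptyset)$. A node is *closed*, and has no children, if $S=S'\supseteq R$. Otherwise it is *open*, and we take the first cell $c$ of $(S\cup S'\cup R)\setminus(S\cap S')$ in a fixed order. The *active* family is $F$ if $c\notin S$, and $F'$ otherwise. A child is obtained by adding to the active family a diagram that contains $c$ and is disjoint from that family. Put
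$$
n(\nu)=n(F)+n(F'),\qquad b(\nu)=(A^2\lambda)^{n(\nu)}\varphi(F)\varphi(F').
$$
Since $b$ does not increase along branches, $\mathcal T=\{\nu:b(\nu)\ge\delta\}$ is a subtree.

**The weights.** At every gate in a plaquette of $F$, split $\exp(-\mathrm i\int V_X)$ into the identity and a remainder, whose entries are at most $h\sup_t\|V_X(t)\|$. Call a choice of the remainder an *insertion*. This gives $w_x(F)=\sum_\alpha w_\alpha$, where $\alpha$ specifies the entering value in each cell, the $|\alpha|$ insertions, and the outgoing spins at each insertion. Spins change only at insertions, so $\alpha$ determines the path on $S(F)$.

Let $\Delta>0$ bound the norms $\|V_X\|$ and let $k$ bound the sizes $|X|$. Draw $\alpha$ by making each gate an insertion independently with probability $2^k\Delta h/(1+2^k\Delta h)$, and choosing the spin values uniformly. Let $\pi_\alpha$ be the probability of $\alpha$. Define $\tilde w_x(F)$ as the average of $N_s$ independent copies of $w_\alpha/\pi_\alpha$, with $\tilde w_x(\emptyset)=1$. Each estimate is computed once and stored.

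**The least-squares problem.** Introduce unknowns $y(S,x)$ and $y(S,x')$ for the sets occurring in $\mathcal T$, and identify the two when $S\supseteq R$. Let $[F,x]$ be the linear form $y\mapsto\tilde w_x(F)\,y(S(F),x)$. For an open node $\nu\in\mathcal T$ with $F$ active, define
$$
r_\nu=[F,x]-\sum_{\text{children }(F\cup\{\mathfrak q\},F')\in\mathcal T}[F\cup\{\mathfrak q\},x],\qquad p_\nu=[F',x'],\qquad a_\nu=a(F').
$$
If $F'$ is active, exchange $(F,x)$ and $(F',x')$. With $\Theta_\nu=A^{2|R|}\delta^{1-\theta}b(\nu)^\theta$, set
$$
J(y)=\sum_{\nu\in\mathcal T\text{ open}}\Big(\frac{a_\nu^2}{\Theta_\nu}|r_\nu(y)|^2+\frac{\Theta_\nu}{a_\nu^2}|p_\nu(y)|^2\Big). \tag{10}
$$
Minimize $J$ subject to $y(\emptyset,x)=1$, and return $\tilde v(x')=y(\emptyset,x')$.

## 4. Numerical analysis for the Monte Carlo method

### 4.1. Notation and assumptions

**(H1)** Every $X\in\mathcal X$ has at most $k$ spins, and every spin lies in at most $D$ such sets. Also, $\|V_X(t)\|\le\Delta$ and $\|E_X(t)\|\le\mathscr E$.

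**(H2)** There are $L,\kappa>0$ and $\eta\in(0,1]$ such that
$$
\int_0^Lt|B_0(t)|\,dt\le\kappa,\qquad |B_0(t)|\le\kappa L^{-2}(t/L)^{-1-\eta}\quad\text{for }t\ge L .
$$

**(H3)** With $\gamma=\int_{\mathbb R}B_0(t)\,dt$,
$$
\gamma L\ge K(1+\kappa),\qquad\Delta L\le e^{-K(1+\kappa)} .
$$

No decay of $B_1$ is required. In Sections 4 and 5, $C$ denotes constants depending only on $k,D,\eta$.

Take $\theta=2/(2+\eta)$. Let $\varphi(e)=1$ for plaquettes and links, and $\varphi(e)=\min(1,64\kappa m^{-1-\eta})$ for a bond between slabs whose indices differ by $m$. Since $\theta(1+\eta)>1$,
$$
\Phi:=\max_c\sum_{e\ni c}\varphi(e)^\theta\le C(1+\kappa).
$$
Put
$$
k_0=k(kD+3),\qquad\lambda=e^{-K(1+\kappa)/(2k_0)},\qquad A=e^{C_0(1+\kappa)},
$$
where $C_0=C_0(k,D,\eta)$ comes from Proposition 5 below and does not depend on $K$. Finally, fix $K=K(k,D,\eta)$ so large that, for all $\kappa$,
$$
2^{k+2}e^{-K/2}\le1,\qquad A^3\lambda\le1,\qquad16e^\Phi(A^2\lambda)^\theta\le1. \tag{11}
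$$

Cost is counted in exact arithmetic. Elementary functions, exponentials of matrices of fixed size, uniform and Gaussian random numbers, and the step integrals of the data have unit cost.

### 4.2. Main results and discussions on the error growth

**Theorem 2.** *Assume (H1)–(H3). For every $N$, $t\ge0$ and $\varepsilon\in(0,1)$, the parameters $h,\delta,N_s$ can be chosen so that the following hold.*

- *Sampling: the law of the output $x$ is within total variation distance $\varepsilon$ of $\langle x|\rho_s(t)|x\rangle$.*
- *Observables: for any Hermitian $O$ acting on a bounded number of spins,*
$$
|\mathbb E\tilde O-\operatorname{tr}(O\rho_s(t))|\le\varepsilon\|O\|,\qquad\operatorname{Var}\tilde O\le\|O\|^2 .
$$
- *Cost: one run takes at most $C'\big(N(1+t)(1+\mathscr E)/\varepsilon\big)^p$ operations.*

*The exponent $p$ depends only on $\eta$. The constant $C'$ depends only on $k,D,\eta,\kappa,L,B(0)$ and the size of the support of $O$.*

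Ohmic and sub-Ohmic baths satisfy the assumptions at every positive temperature.

**Theorem 3.** *Assume (H1), and let $B$ be given by (4) with $0<s\le1$.*

*(a) For every $\beta<\infty$ and $\xi>0$ there is $\Delta_0>0$ such that Theorem 2 applies whenever $\Delta\le\Delta_0$. For $\xi\le1$ one can take $\Delta_0=c_1\xi$, with $c_1=c_1(k,D,s,\beta,\omega_c)>0$.*

*(b) For every $\Delta>0$ and $\xi>0$ there is $\beta_0>0$ such that Theorem 2 applies whenever $0<\beta\le\beta_0$.*

*Neither threshold depends on $N$, $t$ or $\mathscr E$.*

Call a class of models *BQP-hard* if a randomized algorithm that samples $\langle x|\rho_s(t)|x\rangle$ within total variation distance $1/10$, in time polynomial in $N$, $t$ and the input length, would imply $\mathrm{BPP}=\mathrm{BQP}$.

**Theorem 4.** *Let $B$ be given by (4), with $s,\xi>0$ and $\beta<\infty$. Take $k=2$, $D=4$ and $\mathscr E$ a sufficiently large constant.*

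*(a) There is $\Delta_1<\infty$ such that the class (H1) is BQP-hard for $\Delta\ge\Delta_1$. For $s=1$ one can take $\Delta_1=c_2\xi$, with $c_2=c_2(\beta,\omega_c)$.*

*(b) If $s>2$, the class is BQP-hard for every $\Delta>0$, even on a chain.*

We make three comments.

- The variance bound is independent of $t$, and the bias is at most linear in the number of gates. In [1], the bound for the Dyson series grows like $\exp(Ct^2)$ and the inchworm bound grows at least exponentially. Our method is a different resummation, so Theorem 2 does not improve those bounds for the inchworm algorithm itself.
- The time may greatly exceed $1/\Delta$, and the diagonal energies may greatly exceed the temperature. Thus Theorem 3 covers dissipative Ising spin glasses and annealing schedules at weak tunneling, however slowly they relax.
- The constants and the exponent $p$ are large. The theorems concern the growth of the cost, and we make no claim of practical efficiency.

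### 4.3. Outline of the proof

We bound the diagram weights, count the nodes of the tree, and control the error of the least-squares solution. Throughout, (H1)–(H3) are assumed. For random functions, the squared norm (1) also includes the expectation over the samples $\alpha$.

**Proposition 5.** *There is $C_0=C_0(k,D,\eta)$ such that every family $F$, with $S=S(F)$, satisfies*
$$
\|w_x(F)Y(S,x)\|\le a(F),\qquad\|(\tilde w_x(F)-w_x(F))Y(S,x)\|\le A^{|S|}N_s^{-1/2}.
$$

The sampling error is thus exponential only in the size of the family, which is $O(|R|+\log(1/\delta))$ on $\mathcal T$.

**Proposition 6.** *Every node satisfies $|S|,|S'|\le|R|+n(\nu)$. The sum of $b^\theta$ over the children of $\nu$ that add a nontrivial diagram is at most $b(\nu)^\theta$. Moreover,*
$$
\sum_\nu b(\nu)^\theta\le2\cdot16^{|R|}.
$$
*In particular $|\mathcal T|\le2\cdot16^{|R|}/\delta$. The tree $\mathcal T$ can be listed in time polynomial in $|\mathcal T|$ and $|\Lambda|$.*

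**Proposition 7.** *Whatever the values of the estimates $\tilde w$, if $\psi(x,\zeta)\ne0$ then*
$$
|\tilde v(x')-v(x')|\le\frac{J(Y)}{|\psi(x,\zeta)|^2}.
$$

The denominator is exactly the Born density. It cancels when the error is averaged, so no lower bound on $|\psi|$ is needed.

**Proposition 8.** *Let $x'$ be obtained from $x$ by flipping a fixed nonempty set of spins, and let $(x,\zeta)$ have the Born law of $\psi$. If $N_s\ge4(16A)^{2|R|}\delta^{-8}$, then*
$$
\mathbb E|\tilde v(x')-v(x')|\le16(16A^2)^{|R|}\,\delta^{1-\theta}.
$$

## 5. Proofs of estimates for the Monte Carlo method

### 5.1. Proof of Proposition 1 — Accumulation of errors

A gate on $X$ preserves the joint marginal of $\zeta$ and the spins outside $X$. The exact update samples the new conditional law of the spins in $X$. It therefore carries one Born law to the next.

Since $\|v\|_2\ge1$, the normalizations of $v$ and $\tilde v$ differ by at most $2\|\tilde v-v\|_2$. The outcome laws of two unit vectors differ in total variation by at most the distance between the vectors. So one approximate step, started from the exact law, makes an error of at most $2\varepsilon_m$. Markov kernels contract total variation, and the first claim follows by induction.

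For the observable, the error of the law contributes at most $4\|O\|\sum_{m<n}\varepsilon_m$. The error of the last vector contributes at most $4\|O\|\varepsilon_n$. ∎

### 5.2. Proof of Proposition 5 — Estimation of the weights

**(i) The kernel.** For slabs $I,I'$ whose indices differ by $m\ge1$,
$$
\int_I\int_{I'}|B_0(t-u)|\,du\,dt\le16\kappa m^{-1-\eta}. \tag{12}
$$
For $m=1$, the integral is at most $\int_0^{4L}t|B_0(t)|\,dt\le4\kappa$. For $m\ge2$, the slabs have length at most $2L$ and distance at least $mL/2$, and (H2) applies. Consequently the entries of $G$ that join a cell to all other cells have total modulus at most $C\kappa$.

Also, $\int_I\int_{\mathbb R\setminus I}|B_0|\le2\int_0^\infty\min(t,2L)|B_0(t)|\,dt\le C\kappa$. Hence the indicator array $1_c$ of a cell of length at least $L$ satisfies
$$
\langle1_c,1_c\rangle\ge\gamma L-C\kappa. \tag{13}
$$

**(ii) $Y$ is an amplitude.** Fix $\tau\in\{\pm1\}^S$ and modify the circuit as follows. Delete the gates of all plaquettes meeting $S$. When a spin enters a cell $c\in S$ from a cell outside $S$, project it onto $\tau_c$. When it enters $c$ from a cell of $S$, or from the initial state, its value is known, and we flip it if necessary to $\tau_c$. All these operations are contractions independent of $\zeta$. Call the output $\psi^\tau$.

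Undo the expansion in the definition of $Y(S,x)$. Factors disjoint from $S$ recover their values $f_e$. A factor meeting $S$ leaves the terms $\bar f_{e,c}$ with $c\notin S$. The prefactor, the exponentials in $u_c$ and the bonds combine into $e^{z\cdot\sigma-Q(\sigma)}$, with $\sigma=\bar\sigma$ on $S$. On the event $\bar\sigma|_S=\tau$, the result is the path sum for $\psi^\tau$, multiplied by phases and by indicators that depend only on $\bar\sigma$. Hence on this event
$$
|Y(S,x)|\le|\psi^\tau(x^\tau,\zeta)|. \tag{14}
$$
Here $x^\tau$ is $x$ with the spins whose last cell lies in $S$ overwritten by $\tau$. The map $x\mapsto x^\tau$ is at most $2^{|S|}$-to-one.

**(iii) An exponential moment.** Let $\phi$ be a real array supported on $S$, with entries of modulus at most $2$. Regard $\tau$ as an array supported on $S$, and write $\phi_c,\tau_c$ for the restrictions to $c$. We claim
$$
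\|e^{z\cdot\phi}\psi^\tau\|^2\le\exp\Big(C\kappa|S|+\sum_{c\in S}\big[\langle\tau_c+\phi_c,\tau_c+\phi_c\rangle-\langle\tau_c,\tau_c\rangle\big]\Big). \tag{15}
$$
The measure $e^{2\operatorname{Re}z\cdot\phi}d\mu$ equals $e^{\langle\phi,\phi\rangle}$ times the translate of $\mu$ under $\zeta_i\mapsto\zeta_i+\sum_l\phi_{il}\bar g_l$. This translation adds $(G^{\mathsf T}\phi_i)_j$ to $z_{ij}$. In the path sum, it inserts the operator $\exp\big((G^{\mathsf T}\phi_i)_j\sigma^z_i\big)$ at each bath gate.

On $S$ the spins equal $\tau$, so these operators are scalars, and their product has modulus $e^{\langle\phi,\tau\rangle}$. Outside $S$ the product of their norms is at most $e^{C\kappa|S|}$. The left side of (15) is thus at most $\exp(\langle\phi,\phi\rangle+2\langle\phi,\tau\rangle+C\kappa|S|)$. Terms joining different cells contribute at most $C\kappa|S|$, which proves (15).

**(iv) A single term.** Fix $\alpha$, and hence the path $\sigma$ on $S$, and work on the event $\bar\sigma|_S=\tau$. Call a cell *reversed* if $\sigma_c\equiv-\tau_c$. Let $n_1$ be the number of plaquettes with an insertion, and $n_2$ the number of reversed cells. If the elapsed time is less than $L$, a reversed cell violates the initial condition and $w_\alpha=0$. We may therefore use (6) and (13) for every reversed cell.

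By (i),
$$
|u_c|^2\le\exp\big(2\operatorname{Re}z\cdot d_c-\langle\sigma_c,\sigma_c\rangle+\langle\tau_c,\tau_c\rangle+C\kappa\big). \tag{16}
$$
Choose $\phi_c=-\tau_c$ on reversed cells and $\phi_c=d_c$ on the others. On a reversed cell, $d_c=2\phi_c$, and $\operatorname{Re}z\cdot\phi_c\le0$ by (6). So (16) remains true with $z\cdot\phi_c$ in place of $z\cdot d_c$. On combining it with (15), the quadratic terms of a cell become
$$
\langle\tau_c+\phi_c,\tau_c+\phi_c\rangle-\langle\sigma_c,\sigma_c\rangle .
$$
This equals $-\langle1_c,1_c\rangle$ for a reversed cell and zero otherwise.

Consider the other terms in $w_\alpha$. Each insertion contributes at most $\Delta h$, each plaquette of $F$ without insertion at most $2$, and each link or decoupled term at most $1$. By (12), a bond of length $m$ contributes at most $e^{\ell}-1\le\varphi(e)e^\ell$, where $\ell=64\kappa m^{-1-\eta}$. The sum of $\ell$ over the bonds of $F$ is at most $C\kappa|S|$, and $F$ has at most $D|S|$ plaquettes. With (13) and (14), we obtain
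$$
\big\|1[\bar\sigma|_S=\tau]\,w_\alpha Y(S,x)\big\|\le e^{C(1+\kappa)|S|}\,\varphi(F)\,(\Delta h)^{|\alpha|}\,e^{-\gamma Ln_2/2}. \tag{17}
$$

**(v) Summation.** Call a cell *marked* if it is reversed or lies in a plaquette with an insertion. There are at most $kn_1+n_2$ marked cells, and $\sigma_c\equiv\tau_c$ on every other cell of $S$.

The contribution of a plaquette or link of $F$ vanishes unless it contains a marked cell. That of a bond vanishes unless both its cells are marked. Every cell of a nontrivial diagram lies in a factor of $F$. So if $w_\alpha\ne0$, every such cell is marked or shares a plaquette or link with a marked cell. This gives
$$
n(F)\le(kD+3)(kn_1+n_2)\le k_0(n_1+n_2). \tag{18}
$$

Put $\lambda_0=\lambda^{k_0}=e^{-K(1+\kappa)/2}$. By (H3) and (18), $e^{-\gamma Ln_2/2}\le\lambda^{n(F)}\lambda_0^{-n_1}$. The sum of the powers of $\Delta h$ over the nonempty insertion patterns of one plaquette is at most
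$$
(1+2^k\Delta h)^{2L/h}-1\le2^{k+2}\Delta L\le\lambda_0 .
$$
This cancels the factor $\lambda_0^{-n_1}$. There are at most $2^{(D+2)|S|}$ choices of $\tau$, of the entering values, and of the plaquettes with insertions. Summing (17) proves the first estimate, for a suitable $C_0$.

For the second estimate, $\pi_\alpha\ge C^{-|S|}(\Delta h)^{|\alpha|}$, since $\Delta L\le1$. Summing (17) over $\tau$ and enlarging $C_0$ gives $\|w_\alpha Y\|\le A^{|S|}\pi_\alpha$. One sample therefore has second moment
$$
\sum_\alpha\pi_\alpha^{-1}\|w_\alpha Y\|^2\le A^{2|S|}.
$$
The samples are independent and unbiased, and the estimate follows. ∎

### 5.3. Proof of Proposition 6 — Size of the tree

A trivial diagram is always placed at a cell of $S\cup S'\cup R$. By induction, $S\cup S'$ is contained in the union of $R$ and the nontrivial diagrams. This proves $|S|,|S'|\le|R|+n(\nu)$. Each step enlarges $S$ or $S'$, so the depth of $\nu$ is at most $2|R|+2n(\nu)$.

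Keep each factor independently with probability $\varphi(e)^\theta/(1+\varphi(e)^\theta)$. The connected component of a cell $c$ equals a given diagram $\mathfrak q\ni c$ with probability
$$
\varphi(\mathfrak q)^\theta\prod_{e\text{ meeting }\mathfrak q}(1+\varphi(e)^\theta)^{-1}\ge\varphi(\mathfrak q)^\theta e^{-\Phi|\mathfrak q|}.
$$
Hence
$$
\sum_{\mathfrak q\ni c}e^{-\Phi|\mathfrak q|}\varphi(\mathfrak q)^\theta\le1. \tag{19}
$$
With (11), this proves the claim about the children.

Give $\nu$ the mass $4^{-\operatorname{depth}\nu}e^{-\Phi n(\nu)}(\varphi(F)\varphi(F'))^\theta$. By (19), the children of a node, including the trivial one, have at most half its mass in total. The total mass is therefore at most $2$. By (11) and the depth bound, $b(\nu)^\theta$ is at most $16^{|R|}$ times the mass of $\nu$. This proves the bound on $\sum_\nu b(\nu)^\theta$, and hence the bound on $|\mathcal T|$.

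Every diagram containing $c$ can be grown from the trivial one by adding one factor at a time while staying connected. The value of $b$ does not increase in this process. The children in $\mathcal T$ can thus be found by a search that tries every factor at each stage and stops when $b<\delta$. ∎

### 5.4. Proof of Proposition 7 — Error of the least-squares solution

For linear forms $l,l'$, write $(l\wedge l')(y_1,y_2)=l(y_1)l'(y_2)-l'(y_1)l(y_2)$. Attach to $\nu=(F,F')$ the form
$$
\mathcal W_\nu=[F,x]\wedge[F',x'].
$$
At a closed node, both linear forms are multiples of the same unknown, so $\mathcal W_\nu=0$. At an open node, by definition,
$$
\mathcal W_\nu-\sum_{\text{children }\nu'\in\mathcal T}\mathcal W_{\nu'}=\pm\,r_\nu\wedge p_\nu .
$$
The sum over the open nodes of $\mathcal T$ telescopes to $\mathcal W_{\rm root}=\sum_\nu\pm\,r_\nu\wedge p_\nu$. The two coefficients in each term of (10) are reciprocal, so the Cauchy–Schwarz inequality gives
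$$
|\mathcal W_{\rm root}(y_1,y_2)|\le\sqrt{J(y_1)J(y_2)}. \tag{20}
$$

By (9), $Y$ is an admissible vector of unknowns, and $Y/\psi(x,\zeta)$ satisfies the constraint. A minimizer $y$ therefore has $J(y)\le J(Y)/|\psi(x,\zeta)|^2$. Since
$$
\mathcal W_{\rm root}(Y,y)=\psi(x,\zeta)\tilde v(x')-\psi(x',\zeta),
$$
the claim follows from (20). ∎

### 5.5. Proof of Proposition 8 — Estimation of the mean error

By Proposition 7, the mean error is at most
$$
\sum_{\nu\in\mathcal T\text{ open}}\Big(\frac{a_\nu^2}{\Theta_\nu}\|r_\nu(Y)\|^2+\frac{\Theta_\nu}{a_\nu^2}\|p_\nu(Y)\|^2\Big). \tag{21}
$$
The tree and the coefficients here do not depend on $(x,\zeta)$. Since $x\mapsto x'$ is a bijection, Proposition 5 applies to both families of a node.

Suppose first that the weights are exact. Then $\|p_\nu(Y)\|\le a_\nu$. By (8), $r_\nu(Y)$ is the sum of the terms belonging to children outside $\mathcal T$. Each such child $\nu'=(F_1,F_1')$ adds a nontrivial diagram, and by Proposition 6 it satisfies
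$$
a(F_1)a(F_1')\le A^{2|R|}b(\nu')\le A^{2|R|}\delta^{1-\theta}b(\nu')^\theta .
$$
Summing over these children with Propositions 5 and 6 gives $\|r_\nu(Y)\|\le\Theta_\nu/a_\nu$.

Now include the sampling error. On $\mathcal T$, the condition $A^3\lambda\le1$ gives $A^{n(\nu)}\le1/\delta$. Every family in a node of $\mathcal T$ therefore satisfies
$$
\delta^2\le A^{-n(\nu)}b(\nu)\le a(F)\le A^{|S(F)|}\le A^{|R|}/\delta .
$$
Since $\Theta_\nu\ge A^{2|R|}\delta$, both $a_\nu$ and $\Theta_\nu/a_\nu$ are at least $\delta^2$. Each of $r_\nu(Y)$ and $p_\nu(Y)$ has at most $|\mathcal T|$ terms. By Proposition 5, its sampling error has norm at most
$$
2(16A)^{|R|}\delta^{-2}N_s^{-1/2}\le\delta^2 .
$$
Thus $\|r_\nu(Y)\|\le2\Theta_\nu/a_\nu$ and $\|p_\nu(Y)\|\le2a_\nu$. The sum (21) is at most $8\sum_\nu\Theta_\nu$, and Proposition 6 completes the proof. ∎

### 5.6. Proof of Theorem 2 — Error bounds and cost

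Let $\Psi(t)$ be the exact state of (3) and $\mathcal N$ the total number operator. Each field satisfies $\|W_i(t)\Psi\|\le2\sqrt{B(0)}\,\|(\mathcal N+1)^{1/2}\Psi\|$, as does its commutator with $\mathcal N$. Hence
$$
\frac d{dt}\|(\mathcal N+1)\Psi\|\le2N\sqrt{B(0)}\,\|(\mathcal N+1)\Psi\|^{1/2},
$$
and $\|(\mathcal N+1)\Psi(t)\|\le(1+N\sqrt{B(0)}\,t)^2$.

Over one step, the exact propagator and the product of gates have the same first-order term $-\mathrm i\int H$. Apply Duhamel's formula twice to each. The remainders consist of unitaries applied to integrals of products of two terms of $H$ acting on $\Psi$. Their norms are therefore at most $C'h^2N^2(1+\mathscr E)^2\|(\mathcal N+1)\Psi\|$. Summing over the steps, and dropping a last incomplete step, gives a total error of at most
$$
C'hN^4(1+t)^3(1+\mathscr E)^2 .
$$
Choose $h$ dividing $L$ so that this is at most $\varepsilon/4$, with $1/h$ polynomially bounded.

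There are at most $DNt/h$ system gates, and each needs fewer than $2^k$ ratios. The observable needs a bounded number of ratios. By Propositions 1 and 8, the remaining error is at most $C'(1+Nt/h)\delta^{1-\theta}$, times $\|O\|$ for the observable. This holds for each $\chi$, and hence after averaging over $\chi$. Choose $\delta$ to make it at most $\varepsilon/2$, and take $N_s$ as in Proposition 8. The variance bound follows from $|\tilde O|\le\|O\|$.

Factoring the covariance matrices, listing the trees, sampling the weights and solving the least-squares problems each cost a fixed polynomial in $N$, $t/h$ and $1/\delta$. Since $\theta$ depends only on $\eta$, so does $p$. ∎

## 6. Proofs for thermal baths

In this section, constants $C$ may also depend on the bath, but any dependence on $\xi$ in Sections 6.1 and 6.2 is displayed.

### 6.1. Proof of Theorem 3 — Verification of the assumptions

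Take $\eta=s/2$ and $B_0=B_{\rm vac}+\gamma\mathcal F_\Omega$, where
$$
B_{\rm vac}(t)=\frac{\xi\,\omega_c^{1-s}\,\Gamma(1+s)}{2(\omega_c^{-1}+\mathrm it)^{1+s}},\qquad
\mathcal F_\Omega(t)=\frac1\pi\int_0^\Omega\Big(1-\frac\omega\Omega\Big)\cos\omega t\,d\omega=\frac{1-\cos\Omega t}{\pi\Omega t^2}.
$$
The first function is (4) at zero temperature and has integral zero. The second has integral one. Hence $\int B_0=\gamma$.

The difference $B-B_{\rm vac}$ is the cosine transform of $\xi\omega_c^{1-s}\omega^se^{-\omega/\omega_c}/(e^{\beta\omega}-1)$. Since $e^u-1\le ue^u$ and $s\le1$, the function $B_1=B-B_0$ is real and positive-definite provided
$$
\gamma\le\frac{\pi\xi}\beta\Big(\frac{\omega_c}\Omega\Big)^{1-s}e^{-(\beta+1/\omega_c)\Omega}. \tag{22}
$$

(a) Take $\Omega=\omega_c$ and equality in (22), so that $\gamma=\xi\gamma_1$ with $\gamma_1>0$ independent of $\xi$. Then $|B_0(t)|\le C\xi(1+|t|)^{-1-\eta}$, and (H2) holds for every $L$ with $\kappa=C\xi L^{1-\eta}$.

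Put $L=L_1/\min(\xi,1)$. For $\xi\le1$ we have $\gamma L=\gamma_1L_1$ and $\kappa\le CL_1^{1-\eta}$. For $\xi>1$ both right-hand sides are multiplied by $\xi$. The first condition of (H3) thus holds for a large $L_1$ independent of $\xi$. The second holds for $\Delta\le L^{-1}e^{-K(1+\kappa)}$, and this bound is at least $c_1\xi$ when $\xi\le1$.

(b) Choose $L$ so small that $\Delta L\le e^{-3K}$ and that $B_{\rm vac}$ satisfies (H2) with $\kappa=1$. Put $\gamma=3K/L$. Since $0\le\mathcal F_\Omega(t)\le\min(\Omega,1/(\Omega t^2))$, the function $\gamma\mathcal F_\Omega$ satisfies (H2) with $\kappa=C\gamma\Omega^{-1}\log(2+\Omega L)$. Choose $\Omega$ to make this at most $1$. Then (H2) and (H3) hold with $\kappa=2$, and (22) holds for all small $\beta$. ∎

### 6.2. Proof of Theorem 4(a) — Strong tunneling

We use the threshold theorem [21, 22], with the noise condition formulated as in [23].

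*There is $\eta_*>0$ with the following property. A quantum circuit with one output bit can be compiled in polynomial time into a layered circuit of one- and two-qubit gates, counting idle steps as gates. Qubits may be introduced in a basis state and discarded, and the final basis measurement is decoded classically. Let each gate be replaced by a unitary on its qubits and an environment, written as the ideal gate plus a fault. Suppose that, for every set of $r$ gates, the sum of all terms of the final state with a fault at each of these gates has norm at most $\eta_*^r$. Then the law of the decoded bit is within $1/10$ of the ideal law.*

Implement each layer in two intervals of length $\pi/\Delta$. In the first, apply its gates. In the second, swap every qubit into a fresh spin. This is possible because every unitary has a Hermitian generator of norm at most $\pi$. Each spin is then used only during a window of length at most $\ell=3\pi/\Delta$, and it lies in at most three two-spin terms.

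As with dephasing noise in [24], unused spins stay fresh. Until its window opens at time $t_i$, spin $i$ remains in the state $+1$. Its coupling only displaces the bath, adding the number $2\int_0^{t_i}\operatorname{Im}B(t-u)\,du$ to $W_i(t)$. We cancel this with $E_{\{i\}}$, which is bounded because $\operatorname{Im}B$ is integrable. After the window, the coupling of spin $i$ commutes with all other remaining terms and with the measurement. We may therefore assume that each spin is coupled only during its window.

Regard a gate and its subsequent swaps as one noisy gate, involving at most four spins. The vacated spins join the environment. A fault is the sum of the Dyson terms with at least one coupling vertex in that noisy gate.

We bound the faults as Ng and Preskill do [23]. Given $r$ gates, expand in the couplings of their at most $4r$ spins, leaving the rest of the evolution unitary. In the squared norm, each of the two branches has at least $r$ vertices. Put $I_B=\int_0^\ell\int_0^\ell|B(t-u)|\,du\,dt$. The baths are independent, and a Wick pair on one spin has total weight at most $2I_B$. So if $8I_B\le1$, the squared norm is at most
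$$
\sum_{m\ge r}\frac{(8rI_B)^m}{m!}\le(8eI_B)^r .
$$
The threshold theorem applies once $8eI_B\le\min(1,\eta_*^2)$. Since $I_B\le\ell^2B(0)$, this holds for large $\Delta$.

For $s=1$, two integrations by parts in (4) give $|B(t)|\le C\xi/(1+t^2)$. Then $I_B\le C\xi/\Delta$, and $\Delta\ge c_2\xi$ suffices. ∎

### 6.3. Proof of Theorem 4(b) — Super-Ohmic baths

We use the polaron transformation [3]. Write $B(t)=\int e^{-\mathrm i\omega t}\varrho(\omega)\,d\omega$, and take $g(t)=e^{\mathrm i\omega t}$ in $L^2(\varrho)$. Near zero, $\omega^{-2}\varrho(\omega)=O(|\omega|^{s-3})$, and its derivative is $O(|\omega|^{s-4})$. Since $s>2$, the primitive $f(t)=g(t)/(\mathrm i\omega)$ lies in $L^2(\varrho)$. Put $\mathcal B(t-u)=\langle f(t),f(u)\rangle$. Splitting the integral at $|\omega|=1/|t|$ and integrating by parts gives
$$
|\mathcal B(t)|\le C(1+|t|)^{-\eta'}\qquad\text{for some }\eta'\in(0,1).
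$$

Let $\mathcal D(f)=\exp(a^\dagger(f)-a(f))$ and $P(t)=\prod_i\mathcal D_i(\sigma^z_if(t))$. The state $P(t)^\dagger\Psi(t)$ has the same spin distribution as $\Psi(t)$. It starts from $|x^0\rangle\otimes\Psi_b$, where $\Psi_b$ is a product of coherent states with amplitudes $\pm f(0)$. Up to a phase, it evolves under $\tilde H=P^\dagger H_sP$, where $H_s$ is the system part of (3).

A matrix element of $H_s$ that flips $m\le2$ spins is multiplied in $\tilde H$ by a product $Z(t)$ of $m$ operators $\mathcal D_i(\pm2f(t))$. Put $q=e^{-2\mathcal B(0)}$. The Weyl relations give, in the state $\Psi_b$,
$$
\langle Z(t)\rangle=q^m+O(|\mathcal B(t)|),\qquad
\langle Z(t)^\dagger Z(u)\rangle=q^{2m}+O\big(|\mathcal B(t-u)|+|\mathcal B(t)|+|\mathcal B(u)|\big).
$$
For an interval $I$ of length at most $\ell$, it follows that
$$
\Big\|\int_I(Z(t)-q^m)\Psi_b\,dt\Big\|\le C\ell^{1-\eta'/2}. \tag{23}
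$$

Take a circuit of $n$ nearest-neighbor gates on a chain. Run its gates one at a time, each for a time $\ell$, with a piecewise constant Hamiltonian $H_{\rm id}$ of norm at most $\pi/\ell$. Define $H_s$ by dividing every matrix element of $H_{\rm id}$ that flips $m$ spins by $q^m$. Then $\|\tilde H\|=\|H_s\|\le C/\ell$.

By (23), the operator $M(t)=\int_0^t(\tilde H-H_{\rm id})\,du$ has norm at most $Cn\ell^{-\eta'/2}$ on the subspace $\mathbb C^{2^N}\otimes\Psi_b$. Both $H_{\rm id}$ and its propagator $U_{\rm id}$ preserve this subspace. With $T=n\ell$, Duhamel's formula reads
$$
\tilde U(T,0)-U_{\rm id}(T,0)=-\mathrm i\int_0^T\tilde U(T,t)\,M'(t)\,U_{\rm id}(t,0)\,dt .
$$
Apply it to the initial state and integrate by parts. In every resulting term, $M$ acts on a vector of that subspace, so the error is at most $Cn^2\ell^{-\eta'/2}$.

A choice of $\ell$ polynomial in $n$ makes this less than $1/10$ and gives $\|H_s\|\le\Delta$. The model thus runs an arbitrary quantum circuit in polynomial time. ∎

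## 7. Conclusion

For spin networks in Ohmic or sub-Ohmic baths at positive temperature, the dynamical sign problem and the error amplification can be removed together. The cost is polynomial in the size, the time and the inverse accuracy whenever the tunneling is below a fixed threshold. Some threshold is necessary unless $\mathrm{BPP}=\mathrm{BQP}$, and for weakly coupled Ohmic baths ours has the right order in the coupling.

Assumption (H3) requires noise at zero frequency. It does not cover zero temperature or the exponents $1<s\le2$, and whether Ohmic networks at zero temperature admit such a method remains open. Our hardness proofs use time-dependent Hamiltonians, and the one for Ohmic baths uses general networks of bounded degree. Locating the transition for time-independent models on a lattice is a second open problem.
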